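\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{otherthm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Accessibility without Local Accessibility]
{Accessibility without Local Accessibility and the Loss of Derivatives
in the Cohomological Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

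\begin{abstract}
We show that an accessible partially hyperbolic diffeomorphism need not be
locally accessible, which answers a question of Wilkinson.
The same construction shows that the Liv\v{s}ic regularity theorem for
accessible systems is false without bunching: for every finite $k$, a $C^k$
coboundary over a smooth, volume-preserving, accessible diffeomorphism can have
a transfer function with arbitrarily small H\"older exponent.
We also obtain accessibility classes that are not Lipschitz submanifolds, and
prove that in dimension at least three a fixed proportion of the derivatives is
lost for a $C^1$ open and dense set of non-Anosov conservative diffeomorphisms.
\end{abstract}


\maketitle

\section{Introduction}

\subsection{Local and Global Accessibility}

Let $M$ be a closed connected $C^\infty$ manifold.
A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if it preserves a
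splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles, and there are a
Riemannian metric and continuous positive functions $\nu,\hat\nu<1$ and
$\gamma,\hat\gamma$ such that
$$
\|Df\,v^s\|<\nu(p)<\gamma(p)<\|Df\,v^c\|<\hat\gamma(p)^{-1}<\hat\nu(p)^{-1}<\|Df\,v^u\|
$$
for every $p\in M$ and all unit vectors $v^*\in E^*(p)$.
The bundles $E^s$ and $E^u$ are tangent to foliations $\cW^s$ and $\cW^u$.
An \emph{$su$-path} is made of finitely many legs, each contained in a leaf of
one of them.

The map $f$ is \emph{accessible} if any two points are joined by an $su$-path.
It is \emph{locally accessible} if there is $\ell$ with the following property.
For every $\eps>0$ there is $\delta>0$ such that any two points $p$, $p'$ at
distance less than $\delta$ are joined by an $su$-path with at most $\ell$ legs
that stays $\eps$-close to $p$.

\begin{thm}\label{t.local}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.
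Every $C^\infty$ neighborhood of $A\times\Id$ on $\T^2\times\T^2$ contains a
volume-preserving partially hyperbolic diffeomorphism that is accessible but
not locally accessible.
\end{thm}

In fact, in these examples all $su$-paths that start at a certain point and stay
near it are confined to a smooth hypersurface, whatever their number of legs.

Whether accessibility implies local accessibility was left open by Wilkinson in
the introduction of \cite{Wi}, where a positive answer is judged unlikely.
A closely related question for two-dimensional center appears in \cite[\S3]{RV}.
The background is the following:
\begin{itemize}
\item Katok and Kononenko \cite{KK} characterized coboundaries over locally
accessible diffeomorphisms. They also proved that continuous solutions with
smooth data are smooth, under the further assumption that $E^s$ and $E^u$ are
$C^\infty$ bundles.
\item Dolgopyat and Wilkinson \cite{DW} proved that accessibility holds on a
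$C^1$ open and dense set of partially hyperbolic diffeomorphisms,
volume-preserving or not.
\item Wilkinson \cite{Wi} extended the characterization of coboundaries to all
accessible diffeomorphisms. She also proved a regularity theorem for them, under
a bunching hypothesis. We turn to this hypothesis next.
\end{itemize}

\subsection{Regularity of Transfer Functions}

A continuous solution $\Phi\colon M\to\R$ of the cohomological equation
$$
\phi=\Phi\circ f-\Phi
$$
is called a \emph{transfer function} for $\phi$.
If $f$ is accessible then $\Phi$ is unique up to an additive constant, since a
continuous invariant function is constant along $su$-paths.
For $\beta\notin\Z$ we write $C^\beta$ for the usual H\"older class.

If $f$ is a $C^\infty$ Anosov diffeomorphism and $\phi$ is $C^k$, then $\Phi$ is
$C^\beta$ for every $\beta<k$, with no condition on the rates of $f$; see
\cite{LMM,Jo} and the introduction of \cite{Wi}.
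The partially hyperbolic counterpart does have such a condition.
One says that $f$ is \emph{strongly $r$-bunched} if the functions above can be
chosen so that
$$
\max\{\nu,\hat\nu\}<\min\{\gamma^r,\hat\gamma^r\},\qquad
\nu<\gamma\hat\gamma^r,\qquad \hat\nu<\hat\gamma\gamma^r .
$$
Part IV of \cite[Theorem A]{Wi} states: \emph{if $f$ is accessible and strongly
$r$-bunched, $f$ and $\phi$ are $C^k$ with $k\ge2$, and $r<k-1$ or $r=1$, then
$\Phi$ is $C^r$.}
Examples with a loss of regularity were given by Veech \cite{Ve} and
Dolgopyat \cite{Do1}, but they are not accessible.
We know of no earlier accessible example.

Given $0<\theta<1$, call a diffeomorphism $f$ \emph{$\theta$-irregular} if for
every integer $k\ge1$ there is a continuous function $\Phi$ that is not
$C^{\theta k}$, although $\Phi\circ f-\Phi$ is $C^k$.

\begin{thm}\label{t.loss}
For every $\theta\in(0,1)$ there is a $C^\infty$ volume-preserving, accessible,
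partially hyperbolic diffeomorphism of a closed manifold that is
$\theta$-irregular.
\end{thm}

So given $k$ and $\alpha\in(0,1)$, a $C^k$ coboundary over an accessible system
can have a transfer function that is not $\alpha$-H\"older.
(By Part II of \cite[Theorem A]{Wi}, it is always H\"older with some exponent.)
The amount of bunching required in \cite{Wi} is also nearly the right one:

\begin{thm}\label{t.sharp}
Let $r\ge1$ and $\frac{r+1}{r+2}<\theta<1$.
There is a $C^\infty$ volume-preserving, accessible, strongly $r$-bunched
partially hyperbolic diffeomorphism of $\T^4$ that is $\theta$-irregular.
\end{thm}

Indeed, consider the assertion that $C^k$ coboundaries have transfer functions
of class $C^\beta$ for all $\beta<k-1$.
For accessible strongly $r$-bunched maps it is true when $k\le r+1$, by
\cite{Wi}, and false in general when $k>r+2$, by Theorem~\ref{t.sharp}.

\subsection{Outline of the Construction}

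We start with a map that is hyperbolic along the fibers of a torus bundle.
Its dynamics on the base has two saddles $y_-$ and $y_+$, joined by an orbit
inside an invariant hypersurface $\{w=0\}$.
Within the hypersurface, $y_-$ repels and $y_+$ attracts.
The normal direction is contracted at $y_-$ and expanded at $y_+$, at a rate $c$.

Then we perturb. Far from the connecting orbit we push in all directions.
Near it we push only along the hypersurface, which is enough for long $su$-paths
to escape. The result is accessible.
However, an open piece of the hypersurface has its entire orbit in the region
where the hypersurface is preserved. Short $su$-paths cannot leave this piece.

Next we place a thin bump function beside this piece.
Iteration widens it in the normal direction, at rate $c$, \emph{both} in the
future and in the past. Iteration also makes it narrower in some other
directions, at a rate $\sigma$.
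A Birkhoff sum of the bump has a coboundary that involves only its two extreme
iterates, and this gives $\theta$-irregularity for $\theta>\sigma/(\sigma+c)$.

Domination seems to impose $c<\sigma$.
To get around this we use two Anosov flows that run at variable speeds.
The future of the bump depends only on the first flow, which contracts weakly.
Its past depends only on the second, which expands weakly.

\subsection{Further Results}

J.~Rodriguez Hertz and V\'asquez \cite{RV} proved that the accessibility classes
of a $C^2$, dynamically coherent, center bunched diffeomorphism with
two-dimensional center are $C^1$ submanifolds.
Wilkinson \cite{Wi} conjectured that the classes are smooth in any center
dimension, under bunching.
No finite degree of differentiability can replace the bunching assumption:

\begin{corol}\label{c.classes}
For every integer $k\ge1$ there is a $C^k$ volume-preserving partially
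hyperbolic diffeomorphism whose accessibility classes are compact topological
hypersurfaces, none of which is a Lipschitz submanifold.
\end{corol}

The examples above are special. A loss of \emph{some} proportion of the
derivatives, on the other hand, is typical.
Let $\Diff^r_\vol(M)$ be the space of $C^r$ diffeomorphisms that preserve a given
smooth volume.

\begin{thm}\label{t.generic}
Let $\dim M\ge3$. There is a $C^1$ open and dense subset of
$\Diff^\infty_\vol(M)$ in which every map is either Anosov or $\theta$-irregular
for some $\theta<1$.
\end{thm}

Within this set, then, a Liv\v{s}ic theorem with a bounded loss of derivatives
holds exactly for the Anosov maps.

\subsection{Questions}

All of our irregular transfer functions come from data of finite smoothness.
We do not decide the following:

\begin{question}
Let $f$ be $C^\infty$, partially hyperbolic and accessible.
Is the transfer function of a $C^\infty$ coboundary always $C^\infty$?
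\end{question}

In Theorem~\ref{t.loss} the dimension of the manifold grows as $\theta\to0$, and
it is essential for the construction that the rates $\nu,\hat\nu,\gamma,\hat\gamma$
may depend on the point.

\begin{question}
Can $\theta$ be arbitrarily small in a fixed dimension, or with constant rates?
\end{question}

\subsection{Organization of the Paper}

In Section~\ref{s.tools} we state a criterion for accessibility and prove two
lemmas used to build transfer functions.
The examples are constructed in Section~\ref{s.examples}.
Theorems~\ref{t.local}, \ref{t.loss}, \ref{t.sharp} and
Corollary~\ref{c.classes} are proved in Section~\ref{s.proofs}.
Section~\ref{s.criterion} contains the proof of the criterion.
Theorem~\ref{t.generic} is proved in Section~\ref{s.generic}, which depends only
on \S\ref{ss.sums}.

\section{Accessibility and Birkhoff Sums}\label{s.tools}

\subsection{Flat Torus Bundles}\label{ss.flat}

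Let $B$ be a closed connected manifold, and let $\pi\colon M\to B$ be a bundle
with fiber $\T^D=\R^D/\Z^D$ whose transition maps are locally constant elements
of $\mathrm{GL}(D,\Z)$.
We call the corresponding charts $\T^D\times B'$, with $B'\subset B$ a coordinate
ball, \emph{flat}.
They define a horizontal distribution, which we identify with $\pi^*TB$.
Each fiber $M_b$ is the quotient of a vector space $E_b$ by a lattice.

Let $f_0$ be a $C^\infty$ diffeomorphism of $M$ that covers a diffeomorphism $H$
of $B$ and has the form $(x,b)\mapsto(Lx,H(b))$ in flat charts, with $L$ a
locally constant automorphism.
Assume that there is an invariant splitting $E=E^s\oplus E^u$ into nonzero
bundles, constant in flat charts, and that for suitable metrics on $E$ and $B$,
\begin{equation}\label{e.dom}
\|L_b|E^s\|\,\max\{1,\|(D_bH)^{-1}\|\}<1,\qquad
\|(L_b|E^u)^{-1}\|\,\max\{1,\|D_bH\|\}<1
\end{equation}
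for all $b\in B$.
Then $f_0$ is partially hyperbolic with horizontal center bundle.
Its accessibility classes are the fibers.

\subsection{An Accessibility Criterion}

Let $V$ be a $C^\infty$ horizontal vector field, so that $V(p)\in T_{\pi(p)}B$.
Let $P_\eps$ be its flow, and put
$$
f_\eps=P_\eps\circ f_0 .
$$
For $b\in B$ and $n\in\Z$, define $V_n\colon M_b\to T_bB$ by
$V_n(p)=(D_bH^n)^{-1}V(f_0^n(p))$.
By \eqref{e.dom}, the derivative of $V_n$ along $E^s$ decays exponentially as
$n\to+\infty$, and its derivative along $E^u$ does so as $n\to-\infty$.
Hence, for $a\in E^s_b$ and $a'\in E^u_b$, the series
\begin{equation}\label{e.Q}
Q(p,a,a')=\sum_{n\in\Z}\big[V_n(p+a+a')-V_n(p+a)-V_n(p+a')+V_n(p)\big]
\end{equation}
converges uniformly in $p\in M_b$.
Let $R_b\subset T_bB$ be the linear span of all the vectors $Q(p,a,a')$.

\begin{prop}\label{p.criterion}
Let $O\subset B$ be an open set whose complement is nonempty and connected.
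Let $\zeta$ be a smooth real function on a neighborhood of $\overline O$.
Assume that:
\begin{enumerate}
\item $R_b=T_bB$ for every $b\notin O$;
\item $d\zeta$ does not vanish identically on $R_b$, for any $b\in\overline O$.
\end{enumerate}
Then $f_\eps$ is accessible for every sufficiently small $\eps>0$.
\end{prop}

No bunching is assumed here. The proof is in Section~\ref{s.criterion}.

\subsection{Building Transfer Functions}\label{ss.sums}

Higher derivatives are always measured in a fixed finite atlas.
The letter $C$ denotes constants that do not depend on $n$.
They may depend on the order of differentiation.

\begin{lemma}\label{l.chain}
Let $G$ be a $C^\infty$ diffeomorphism of a closed Riemannian manifold, and let
$\mu>1$, $n_0\ge0$ and $i\ge1$.
There is $C$ such that $\|D^iG^n(p)\|\le C\mu^{in}$ whenever $\|DG\|\le\mu$ at
all but at most $n_0$ terms of the sequence $p,G(p),\dots,G^{n-1}(p)$.
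\end{lemma}

\begin{proof}
Along any piece of length $j$ of this orbit segment we have
$\|DG^j\|\le C\mu^j$. This settles the case $i=1$.
Let $i\ge2$ and assume the bound for lower orders.
By the chain rule, $D^iG^{j+1}=DG\cdot D^iG^j+O(\mu^{ij})$. Therefore
$$
\|D^iG^n(p)\|\le C\sum_{j\le n}\mu^{n-j}\mu^{ij}\le C\mu^{in}. \qedhere
$$
\end{proof}

The next lemma is a familiar telescoping device.
Compare the examples of Veech \cite{Ve} for toral automorphisms.

\begin{lemma}\label{l.sum}
Let $f$ be a $C^\infty$ diffeomorphism, $k\ge1$ and $\mu>1$.
Let $\psi_n$, $n\ge n_1\ge1$, be smooth functions with $|\psi_n|\le1$ and
$\|\psi_n\circ f^{\pm n}\|_{C^k}\le C\mu^{kn}$.
Put $\kappa_n=n^{-2}\mu^{-kn}$. Then
\begin{equation}\label{e.Phi}
\Phi=\sum_{n\ge n_1}\kappa_n\sum_{-n<j\le n}\psi_n\circ f^{-j}
\end{equation}
is continuous, and $\Phi\circ f-\Phi$ is $C^k$.
\end{lemma}

\begin{proof}
The series converges uniformly, because $\sum 2n\kappa_n<\infty$.
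Moreover,
$\Phi\circ f-\Phi=\sum_n\kappa_n(\psi_n\circ f^{n}-\psi_n\circ f^{-n})$,
and this series converges in $C^k$.
\end{proof}

\section{The Examples}\label{s.examples}

\subsection{A Saddle Connection}

Let $m\ge1$ and $N=(\R/2\pi\Z)^{m+1}$, with coordinates $y=(z,w)$, where
$z=(z_1,\dots,z_m)$. We regard $w$ as a number in $(-\pi,\pi]$.
Consider the divergence-free vector field
\begin{equation}\label{e.field}
\dot z_i=\sin z_i\cos w,\qquad \dot w=-\Big(\sum_{i=1}^m\cos z_i\Big)\sin w .
\end{equation}
Let $h$ be its time-$t$ map, for some $t>0$ to be specified, and put $c=mt$.

The hypersurface $\{w=0\}$ is invariant.
It contains the fixed points $y_-=(0,\dots,0,0)$ and $y_+=(\pi,\dots,\pi,0)$, and
$$
D_{y_+}h=(D_{y_-}h)^{-1}=\mathrm{diag}(e^{-t},\dots,e^{-t},e^{c}).
$$
The open segment from $y_-$ to $y_+$ is an orbit of \eqref{e.field}.
Let $(q,0)$ be its midpoint and write $h^j(q,0)=(q_j,0)$.
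Since $|\dot w|\le m|w|$, we have everywhere
\begin{equation}\label{e.w}
e^{-c}|w|\le|w\circ h^{\pm1}|\le e^{c}|w| .
\end{equation}

\subsection{Two Models}

We define two volume-preserving maps $f_0$ of the type described in
\S\ref{ss.flat}. Each comes with a number $\sigma>\log2$ and with two projections
$\xi_\pm\colon M\to X_\pm$.

\medskip
\noindent{\bf Model I.}
Take $m=1$. Let $A$ be the matrix in Theorem~\ref{t.local}, let $e^\sigma$ be its
largest eigenvalue, and choose $t=c\in(0,\sigma)$. Put
$$
M=\T^2\times N,\qquad B=N,\qquad f_0=A\times h .
$$
Let $X_+=X_-=\T^2$, and let both $\xi_+$ and $\xi_-$ be the first projection.
The symmetric part of the derivative of \eqref{e.field} is
$\mathrm{diag}(\cos z\cos w,-\cos z\cos w)$. Thus
\begin{equation}\label{e.Dh}
\|Dh^{\pm1}\|\le e^c ,
\end{equation}
and \eqref{e.dom} holds.

\medskip
\noindent{\bf Model II.}
Take any $m$, and put $t=1$, $c=m$, $\sigma=4$.
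Let $\ell^\pm(y)=\log\|(D_yh)^{\pm1}\|\ge0$.
Fix $K>2$ with $\ell^\pm<K$ everywhere, and an even integer $d\ge K$.

Now let $A\in\mathrm{SL}(d+1,\Z)$ be the companion matrix of
$\lambda^{d+1}-4\lambda^d-1$.
By Rouch\'e's theorem, exactly $d$ of its eigenvalues lie in the open unit disk.
They satisfy $|\lambda|^d=|\lambda-4|^{-1}\in(\frac15,\frac13)$, so
$$
e^{-2/d}<|\lambda|<e^{-1/d}.
$$
The remaining eigenvalue therefore has modulus greater than $e$.
All eigenvalues are simple, since the only nonzero critical point of the
polynomial is outside the unit disk.

Let $X$ be the quotient of $\T^{d+1}\times\R$ by $(x,s+1)\sim(Ax,s)$, with the
suspension flow $g^\tau(x,s)=(x,s+\tau)$.
Give $X$ the metric $ds^2+\sum_i|\lambda_i|^{2s}|du_i|^2$, where the $u_i$ are
complex linear coordinates that diagonalize $A$.
For $\tau>0$, the map $g^\tau$ contracts the stable bundle by factors between
$e^{-2\tau/d}$ and $e^{-\tau/d}$.
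It expands the unstable line by at least $e^\tau$.

Since $\ell^-(y_+)=\ell^+(y_-)=1$, there are smooth functions
$\tau_\pm\colon N\to[2d,Kd]$ such that
$$
\tau_\pm=2d\ \text{ near }y_\pm,\qquad
\tau_\pm=Kd\ \text{ on }\{\ell^\mp\ge2\}.
$$
Let $X_\pm$ be copies of $X$. Put $M=X_-\times X_+\times N$ and
$$
f_0(\xi_-,\xi_+,y)=\big(g^{-\tau_-(y)}\xi_-,\ g^{\tau_+(y)}\xi_+,\ h(y)\big).
$$
Then $M$ is a flat torus bundle over $B=\T^2\times N$, and $f_0$ covers
$$
H(s_-,s_+,y)=\big(s_--\tau_-(y),\ s_++\tau_+(y),\ h(y)\big).
$$
The bundle $E^s$ is the sum of the stable bundle of $g$ in $X_+$ and its unstable
line in $X_-$. The bundle $E^u$ is defined symmetrically.
The exponential rates of contraction on $E^s$ and of expansion on $E^u$ are at
least
$$
\min\{\tau_+/d,\ \tau_-\}>\ell^-\qquad\text{and}\qquad
\min\{\tau_-/d,\ \tau_+\}>\ell^+,
$$
respectively.
If the metric on the factor $\T^2$ of $B$ is multiplied by a small constant, then
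$\|(DH)^{\pm1}\|$ becomes uniformly close to $e^{\ell^\pm}$.
So \eqref{e.dom} holds.

\medskip

From now on we treat the two models together. They share these properties:
\begin{itemize}
\item[(F1)] For each sign, $f_0$ factors through the projection $(\xi_\pm,y)$ to
a diffeomorphism $G_{\pm,0}$ of $X_\pm\times N$.
\item[(F2)] In the product metrics, $\|DG_{+,0}^{-1}\|\le e^\sigma$ on
$X_+\times\{y_+\}$ and $\|DG_{-,0}\|\le e^\sigma$ on $X_-\times\{y_-\}$.
\end{itemize}
In Model II the two maps in (F2) are locally equal to $g^{-2d}\times h^{-1}$ and
$g^{-2d}\times h$, which explains the value $\sigma=4$.
It does not depend on $m$.

\subsection{The Perturbation}

Let $I_-$ be the segment from $y_-$ to $(q,0)$, and $I_+$ the segment from
$(q_1,0)$ to $y_+$.
Fix $\rho_0>0$ so small that their closed $3\rho_0$-neighborhoods are disjoint
embedded balls. Let $O_\pm$ and $O'_\pm$ be their open neighborhoods of radii
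$2\rho_0$ and $\rho_0$.
Let $O$ and $O'$ be the preimages in $B$ of $O_+\cup O_-$ and $O'_+\cup O'_-$.
Since $\dim N\ge2$, the set $B\smallsetminus O$ is connected.

Choose smooth functions $\beta_\pm$ on $N$, equal to $1$ near $\overline{O_\pm}$
and supported in the $3\rho_0$-neighborhood of $I_\pm$. The vector fields
$$
Y_\pm=\partial_w(w\beta_\pm)\,\partial_{z_1}-\partial_{z_1}(w\beta_\pm)\,\partial_w
$$
are divergence-free, and $Y_\pm=\partial_{z_1}$ on $\overline{O_\pm}$.

The horizontal vector field $V$ will be a finite sum
\begin{equation}\label{e.V}
V=\sum_{\ell\ge1}\cos(2\pi\ell x_1)\,v_\ell(b),
\end{equation}
where each $v_\ell$ is a smooth divergence-free vector field on $B$.
In Model I, $x_1$ is the first coordinate of $\T^2$.
In Model II each term is assigned a sign, and an arc of length less than one that
contains the $s_\pm$-projection of $\supp v_\ell$.
In that term, $x_1$ is the first coordinate of the fiber of $X_\pm$ in a flat
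trivialization over this arc. The terms are chosen as follows.
\begin{itemize}
\item In Model I, $v_1=Y_+$, $v_3=Y_-$ and $v_2=v_4=0$.
\item In Model II, take a smooth partition of unity $\varrho_1+\varrho_2=1$ on the
circle, subordinate to two arcs of length less than one.
For $i=1,2$ put $v_i=\varrho_i(s_+)Y_+$, with sign $+$, and
$v_{i+2}=\varrho_i(s_-)Y_-$, with sign $-$.
\item In both models, the fields $v_5,v_6,\dots$ are supported in small balls
disjoint from $O'$, and they span $T_bB$ at every $b\notin O$.
Finitely many suffice, by compactness.
\end{itemize}
The field $V$ is divergence-free, so $f_\eps=P_\eps\circ f_0$ preserves volume.
By construction there are smooth functions $\alpha_\pm$ on $X_\pm$ such that
\begin{equation}\label{e.special}
V=\alpha_\pm(\xi_\pm)\,\partial_{z_1}\qquad\text{wherever }y\in O'_\pm .
\end{equation}

\begin{prop}\label{p.accessible}
In both models, $f_\eps$ is accessible for all small $\eps>0$.
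\end{prop}

\begin{proof}
We claim that $v_\ell(b)\in R_b$ for all $\ell$ and $b$.
Assume that $v_\ell(b)\ne0$, and consider the frequency $\ell x_1$ on the torus
$M_b$. The corresponding Fourier coefficient of $V_0$ is $v_\ell(b)/2$.

This frequency does not occur in $V_n$ for $n\neq0$.
Indeed, the frequencies that come from the term of index $\ell'$ in \eqref{e.V}
are $\ell'$ times a primitive frequency, so only $\ell'=\ell$ matters.
If $v_\ell(H^n(b))\ne0$, that term contributes the frequencies
$\pm\ell\,x_1\circ A^j$, where $j\ne0$.
(In Model I we have $j=n$. In Model II, $|j|$ differs by less than one from a sum
of $|n|$ values of $\tau_\pm\ge2$.)
They differ from $\ell x_1$ because $A$ is hyperbolic.

So the Fourier coefficient of $p\mapsto Q(p,a,a')$ at this frequency is
$$
\tfrac12\big(e^{2\pi i\ell x_1(a)}-1\big)\big(e^{2\pi i\ell x_1(a')}-1\big)\,v_\ell(b).
$$
It lies in the complexification of $R_b$.
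The linear form $x_1$ vanishes on neither the stable nor the unstable space of
$A$, since otherwise the nonzero integer forms $x_1\circ A^j$ would tend to zero
as $j\to+\infty$ or as $j\to-\infty$.
Hence the scalar factor is nonzero for suitable $a$ and $a'$.
This proves the claim.

It follows that $R_b=T_bB$ for $b\notin O$, and that $\partial_{z_1}\in R_b$ for
$b\in\overline O$.
Apply Proposition~\ref{p.criterion}, taking for $\zeta$ a real lift of $z_1$.
\end{proof}

\subsection{Orbits Near the Connection}

Let $P^\pm_\eps$ be the diffeomorphism of $M$ that adds
$\eps\alpha_\pm(\xi_\pm)$ to the coordinate $z_1$, and put
$f_\pm=P_\eps^\pm\circ f_0$.
These auxiliary maps satisfy \eqref{e.w} in place of $h$, and so they preserve the
hypersurface
$$
\Sigma=\{w=0\}\subset M .
$$
By (F1), $f_\pm$ factors to a diffeomorphism $G_\pm$ of $X_\pm\times N$, which
tends to $G_{\pm,0}$ in $C^\infty$ as $\eps\to0$.
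By \eqref{e.special}, for small $\eps$ we have
\begin{equation}\label{e.agree}
\begin{aligned}
f_\eps&=f_+ &&\text{where $h(y)$ is within $\rho_0/2$ of $I_+$,}\\
f_\eps^{-1}&=f_-^{-1} &&\text{where $y$ is within $\rho_0/2$ of $I_-$.}
\end{aligned}
\end{equation}

\begin{lemma}\label{l.trap}
For every $\rho>0$ there is $\eta\in(0,\rho)$ with the following property.
Let $0<\eps<\eta$ and $n\ge0$, and let $p\in M$ satisfy $|z(p)-q|<\eta$ and
$|w(p)|<\eta e^{-cn}$. Then
$$
f_\eps^j(p)=f_+^j(p),\qquad f_\eps^{-j}(p)=f_-^{-j}(p)\qquad\text{for }0\le j\le n,
$$
and
$$
|z(f_\eps^j(p))-q_j|<\rho,\qquad |w(f_\eps^j(p))|<\eta\qquad\text{for }|j|\le n .
$$
\end{lemma}

\begin{proof}
We may assume that $\rho$ is much smaller than $\rho_0$.
By \eqref{e.w}, $|w(f_+^j(p))|<\eta$ for $0\le j\le n$.
Hence the points $z(f_+^j(p))$ form a $C\eta$-pseudo-orbit of the restriction of
$h$ to $\{w=0\}$, which starts $\eta$-close to $q$.
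For this restriction $y_+$ is a hyperbolic sink, and it attracts $q$.
If $\eta$ is small, the pseudo-orbit therefore stays $\rho$-close to the orbit of
$q$. This follows from continuity for a bounded number of steps, and from the
contraction near the sink afterwards.
By \eqref{e.agree} and induction on $j$, we get $f_\eps^j(p)=f_+^j(p)$.
The past is treated in the same way, using $f_-^{-1}$ and $y_-$.
\end{proof}

\section{Proofs of Theorems~\ref{t.local}, \ref{t.loss} and \ref{t.sharp}}
\label{s.proofs}

\subsection{Failure of Local Accessibility}

\begin{proof}[Proof of Theorem~\ref{t.local}]
Use Model I.
If we take first $c$ and then $\eps$ small, the map $f=f_\eps$ is as
$C^\infty$-close to $A\times\Id$ as we wish.
It is accessible by Proposition~\ref{p.accessible}.
We also require that $\eps<\eta$, where $\eta$ is given by Lemma~\ref{l.trap} for
some $\rho$ much smaller than $\rho_0$.
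Put $U=\Sigma\cap\{|z-q|<\eta\}$.

We claim that there is $\delta>0$ such that the local leaves $\cW^s_\delta(p)$ and
$\cW^u_\delta(p)$ lie in $\Sigma$ for every $p\in U$.
The map $f$ is a skew product over $A$, and its stable leaves have bounded slope
over the stable lines of $A$.
So for $p'\in\cW^s_\delta(p)$ we have
$$
d(f^j(p'),f^j(p))\le C\delta e^{-\sigma j}\qquad\text{for all }j\ge0 .
$$
Lemma~\ref{l.trap} applies to $p$ with every $n$, and $f^j(p)\in\Sigma$ for all
$j$.
If $\delta$ is small, \eqref{e.agree} shows that $f^j(p')=f_+^j(p')$ as well, for
all $j\ge0$. By \eqref{e.w},
$$
e^{-cj}|w(p')|\le|w(f^j(p'))|\le C\delta e^{-\sigma j}.
$$
Since $c<\sigma$, this forces $w(p')=0$.
The unstable leaves are handled with $f^{-1}$, and the claim follows.

Now take $p\in\Sigma$ with $z(p)=q$, and an $su$-path that starts at $p$ and stays
in the neighborhood $\{|z-q|<\eta\}$.
Cut it into legs shorter than $\delta$.
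By the claim and induction, the whole path lies in $\Sigma$.
It therefore reaches no point outside $\Sigma$, and $f$ is not locally accessible.
\end{proof}

\subsection{Loss of Derivatives}

\begin{prop}\label{p.irregular}
In both models, if $\sigma/(\sigma+c)<\theta<1$ then $f_\eps$ is
$\theta$-irregular for all small $\eps>0$.
\end{prop}

\begin{proof}
Fix $\delta>0$ with
\begin{equation}\label{e.delta}
\sigma+\delta<\theta(\sigma+c),
\end{equation}
and put $\mu=e^{\sigma+\delta}$.
On $\{|w|\le1\}$ we can write
$$
w\circ G_+^{-1}=J_+\,w,\qquad w\circ G_-=J_-\,w,
$$
with smooth positive functions $J_\pm$.
When $\eps=0$, we have $J_\pm=e^{-c}$ on $X_\pm\times\{y_\pm\}$.
Using also (F2), choose $\rho\in(0,1)$ so small that
$2\rho<\inf_{j\ne0}|q_j-q|$, and that for $\eps<\rho$,
\begin{equation}\label{e.near}
\|DG_\pm^{\mp1}\|\le\mu\quad\text{and}\quad J_\pm\le e^{-c+\delta}
\qquad\text{wherever }d(y,y_\pm)<3\rho .
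\end{equation}
Let $\eta$ be given by Lemma~\ref{l.trap}. Fix $0<\eps<\eta$ and write $f=f_\eps$.

Take smooth functions $\chi_0$ and $\chi_1$ with values in $[0,1]$, such that
$\chi_0$ is supported in $\{|z-q|<\eta\}$ and equals $1$ near $q$, while $\chi_1$
is supported in $(\frac12,1)$ and $\chi_1(\frac34)=1$. Define
$$
W_n=e^{-(\sigma+c)n},\qquad \psi_n=\chi_0(z)\,\chi_1(w/W_n).
$$
For $n$ at least some $n_1$ we have $W_n<\eta e^{-cn}$, so Lemma~\ref{l.trap}
applies to every point of $\supp\psi_n$.

\medskip
\noindent{\bf Step 1.}
\emph{For every $k$ we have $\|\psi_n\circ f^{\pm n}\|_{C^k}\le C\mu^{kn}$.}

Since $f^n=f_+^n$ on $\supp\psi_n$, we have
$\psi_n\circ f^{-n}=\psi_n\circ f_+^{-n}$ on all of $M$.
This function is the lift of $\psi_n\circ G_+^{-n}$, so we may work on
$X_+\times N$. Let $p$ be a point of its support there.

By Lemma~\ref{l.trap}, all but a bounded number of the points $G_+^{-j}(p)$,
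$0\le j<n$, satisfy $d(y,y_+)<3\rho$.
So \eqref{e.near} and Lemma~\ref{l.chain} give
\begin{equation}\label{e.DG}
\|D^iG_+^{-j}(p)\|\le C\mu^{ij}\qquad\text{for }0\le j\le n,\ 1\le i\le k .
\end{equation}
In particular, the derivatives of order $i$ of $\chi_0(z\circ G_+^{-n})$ at $p$
are $O(\mu^{in})$.

The other factor of $\psi_n\circ G_+^{-n}$ is $\chi_1(u)$, where near $p$,
$$
u=\frac{w\,J_n}{W_n},\qquad J_n=\prod_{j=0}^{n-1}J_+\circ G_+^{-j}.
$$
By \eqref{e.near} we have $J_n(p)\le Ce^{(-c+\delta)n}$, that is,
$J_n(p)/W_n\le C\mu^n$.
By \eqref{e.DG} we have $\|D^i\log J_n(p)\|\le C\mu^{in}$, and hence
$\|D^iJ_n(p)\|\le CJ_n(p)\mu^{in}$.
Finally $|u(p)|\le1$, because $p$ is in the support.
The Leibniz rule now gives, for $1\le i\le k$,
$$
\|D^iu(p)\|\le C\,|u(p)|\,\mu^{in}+C\,\frac{J_n(p)}{W_n}\,\mu^{(i-1)n}\le C\mu^{in}.
$$
This proves the bound for $\psi_n\circ f^{-n}$.
The function $\psi_n\circ f^{n}$ is the lift of $\psi_n\circ G_-^{n}$.
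The same argument applies to it, with $G_-$, $J_-$, $y_-$ in place of $G_+^{-1}$,
$J_+$, $y_+$.

\medskip
\noindent{\bf Step 2.}
Fix $k$ and define $\Phi$ by \eqref{e.Phi}.
By Lemma~\ref{l.sum}, $\Phi$ is continuous and $\Phi\circ f-\Phi$ is $C^k$.
For $0<|j|\le n$, the support of $\psi_n\circ f^{-j}$ lies in $\{|z-q_j|<\rho\}$,
which is disjoint from $\{|z-q|<\eta\}$. Therefore
\begin{equation}\label{e.ridges}
\Phi=\chi_0(z)\sum_{n\ge n_1}\kappa_n\,\chi_1(w/W_n)
\qquad\text{on }\{|z-q|<\eta\}.
\end{equation}
The terms have disjoint supports, since $W_{n+1}<W_n/2$.

Restrict $\Phi$ to a curve along which $z=q$ and only $w$ varies.
It vanishes for $w\le0$. If it were $C^{\theta k}$, it would thus be
$O(w^{\theta k})$ as $w\to0^+$.
But its value at $w=\frac34W_n$ is $\kappa_n=n^{-2}e^{-k(\sigma+\delta)n}$, and by
\eqref{e.delta},
\begin{equation}\label{e.blow}
\kappa_n/W_n^{\theta k}\to\infty .
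\end{equation}
So $\Phi$ is not $C^{\theta k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.loss}]
Use Model II, with $m$ so large that $4/(4+m)<\theta$, and apply
Propositions~\ref{p.accessible} and \ref{p.irregular}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
Use Model I, with $c<\sigma/(r+1)$ so close to $\sigma/(r+1)$ that
$\sigma/(\sigma+c)<\theta$.
By \eqref{e.Dh}, for $f_0$ we may take $\nu=\hat\nu$ slightly above $e^{-\sigma}$
and $\gamma=\hat\gamma$ slightly below $e^{-c}$.
Thus $f_0$ is strongly $r$-bunched. This is a $C^1$ open condition, so it holds
for $f_\eps$ when $\eps$ is small.
Now apply Propositions~\ref{p.accessible} and \ref{p.irregular}.
\end{proof}

\subsection{Non-Lipschitz Accessibility Classes}

\begin{proof}[Proof of Corollary~\ref{c.classes}]
Take $f$ as in the proof of Theorem~\ref{t.loss}, with $\theta<1/k$.
Let $\Phi$ be the function constructed above, and $\phi=\Phi\circ f-\Phi$.
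The skew product
$$
F(p,s)=(f(p),s+\phi(p))
$$
on $M\times\R/\Z$ is $C^k$ and preserves volume.
It is partially hyperbolic, and its stable and unstable leaves project onto those
of $f$; see \cite[\S3]{Wi}.
The continuous function $s-\Phi(p)$ is $F$-invariant, and hence constant on
accessibility classes.
Since $f$ is accessible, each class projects onto $M$.
So the classes are exactly the vertical translates of the graph of $\Phi$.

On the curve used in Step 2, take the points $w=W_n/2$ and $w=W_n$.
By \eqref{e.ridges}, $\Phi$ vanishes at both, so the corresponding points of the
graph are at distance $O(W_n)$.
Consider a path between them inside the graph.
If it leaves the region where $\chi_0=1$ and $|w|<1$, then its length is bounded
below independently of $n$.
Otherwise it crosses $\{w=\frac34W_n\}$, where $\Phi=\kappa_n$, and its length is
at least $\kappa_n$.
By \eqref{e.blow}, $\kappa_n/W_n\to\infty$.
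On a compact connected Lipschitz submanifold the intrinsic and ambient distances
are comparable, so the graph is not one.
\end{proof}

\section{Proof of Proposition~\ref{p.criterion}}\label{s.criterion}

The proof combines Brin's quadrilaterals \cite{Br} with a degree argument, as in
\cite{DW}. The holonomy is computed to first order in $\eps$.
For general results of this kind on invariant bundles, see \cite{Do2,PSW}.

\subsection{The Invariant Bundles}

On each fiber $M_b$ define a $T_bB$-valued $1$-form $\omega_b$ by
\begin{equation}\label{e.omega}
\omega_b(a)=-\sum_{n\ge1}\partial_aV_n\quad(a\in E^s_b),\qquad
\omega_b(a')=\sum_{n\le0}\partial_{a'}V_n\quad(a'\in E^u_b).
\end{equation}
The series converge uniformly on $M$, so $\omega_b$ depends continuously on $b$
and on the point of the fiber.

\begin{lemma}\label{l.bundles}
For small $\eps$, the stable and unstable bundles of $f_\eps$ are the graphs of
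linear maps $\Lambda_\eps$ from $E^s$ and $E^u$ to the horizontal bundle.
Moreover, $\Lambda_\eps/\eps\to\omega$ uniformly on $M$ as $\eps\to0$.
\end{lemma}

\begin{proof}
In flat charts, $P_\eps(x,b)=(x,\,b+\eps V(x,b)+O(\eps^2))$, with the error
measured in $C^1$.
So for $a$ vertical and $v$ horizontal,
$$
D_pf_\eps(a,v)=\big(L_\eps(p)a,\ S_\eps(p)v+T_\eps(p)a\big).
$$
Here $L_\eps$ equals $L$ in flat charts, and thus preserves $E^s$ and $E^u$.
Furthermore $S_\eps=DH+O(\eps)$ and
$T_\eps(p)a=\eps\,\partial_{La}V(f_0(p))+O(\eps^2|a|)$.

The graph of $\Lambda$ over $E^s$ or $E^u$ is invariant if and only if
\begin{equation}\label{e.graph}
\Lambda(f_\eps(p))\,L_\eps(p)=S_\eps(p)\,\Lambda(p)+T_\eps(p).
\end{equation}
Write $L^n_\eps$ and $S^n_\eps$, $n\in\Z$, for the cocycles generated by $L_\eps$
and $S_\eps$ over $f_\eps$, and put
$$
\Theta_n(p)=S_\eps^{n}(p)^{-1}\,T_\eps(f_\eps^{n-1}(p))\,L_\eps^{n-1}(p).
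$$
By \eqref{e.dom} and compactness, there is $\lambda<1$ such that for all small
$\eps$, the norm of $\Theta_n$ is at most $C\eps\lambda^{|n|}$ on $E^s$ for
$n\ge1$, and on $E^u$ for $n\le0$.
Thus \eqref{e.graph} is solved by $\Lambda_\eps=-\sum_{n\ge1}\Theta_n$ on $E^s$,
and by $\Lambda_\eps=\sum_{n\le0}\Theta_n$ on $E^u$.
The two graphs are invariant and uniformly close to $E^s$ and $E^u$, so they are
the stable and unstable bundles of $f_\eps$.
For each fixed $n$ we have $\Theta_n a/\eps\to\partial_aV_n$, uniformly over unit
vectors $a$. The geometric bound allows us to pass to the limit in the sums.
\end{proof}

\subsection{Lifting Polygons}

Work in a flat chart $\T^D\times B'$.
A \emph{polygon} is a path in $\R^D$ made of finitely many segments, each parallel
to $E^s$ or to $E^u$.

By Lemma~\ref{l.bundles}, the stable and unstable leaves of $f_\eps$ project
locally diffeomorphically to the affine subspaces parallel to $E^s$ and $E^u$, and
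they have slope $O(\eps)$.
Fix a bound on the length of the polygons and a compact subset of $B'$.
If $\eps$ is small and $b$ lies in this subset, then every polygon $\Gamma$ from
$x$ lifts uniquely to an $su$-path of $f_\eps$ from $(x,b)$.
The lift depends continuously on the vertices, because the foliations are
continuous. Its base coordinate solves $\dot b=\Lambda_\eps(\dot x)$, and so it
ends at
\begin{equation}\label{e.lift}
b+\eps\int_\Gamma\omega_b+o(\eps),
\end{equation}
with a uniform error.
If $\Gamma$ is closed, then the fiber coordinate returns exactly to $x$.

By \eqref{e.omega}, the integral of $\omega_b$ around the parallelogram with
vertices $p$, $p+a$, $p+a+a'$, $p+a'$ is $Q(p,a,a')$.
Any base point can be joined to $p$ by two segments, and traversing these back and
forth does not change the integral.
Hence \emph{every vector $Q(p,a,a')$ is the integral of $\omega_b$ along a closed
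polygon with any prescribed base point}.

\subsection{Open Classes}

\begin{lemma}\label{l.open}
If $R_{\pi(p_0)}=T_{\pi(p_0)}B$, then $p_0$ has a neighborhood such that, for all
small $\eps>0$, each of its points is interior to its $f_\eps$-accessibility class.
\end{lemma}

\begin{proof}
Write $p_0=(x_0,b_0)$ and $n=\dim B$.
Choose closed polygons $\Gamma_1,\dots,\Gamma_n$ based at $x_0$ along which the
integrals of $\omega_{b_0}$ form a basis.
After a linear change of coordinates in $B'$, this is the standard basis of $\R^n$.
We use the maximum norm on $\R^n$.

For $j\in\Z$ and $s\in[0,1)$, let $\Gamma_i^{j+s}$ be the polygon that traverses
$\Gamma_i$ exactly $j$ times (backwards if $j<0$), and then traverses the copy of
$\Gamma_i$ scaled by $s$ about $x_0$.
For $t\in\R^n$, let $\Gamma^t$ be the concatenation of
$\Gamma_1^{t_1},\dots,\Gamma_n^{t_n}$.
The function $t\mapsto\int_{\Gamma^t}\omega_{b_0}-t$ is continuous and
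$\Z^n$-periodic, so its norm is bounded by some $K$.

Restrict $t$ to the cube $\|t\|\le K+2$.
Let $p=(x,b)$ be close to $p_0$, translate $\Gamma^t$ to the base point $x$, and
lift it from $p$.
By \eqref{e.lift} and the continuity of $\omega$, if $p$ is close enough to $p_0$
and $\eps$ is small enough, then the lift ends at
$$
\big(x,\ b+\eps(t+e(t))\big),\qquad\text{with }\|e(t)\|\le K+1 .
$$
The function $e$ is continuous. This includes the parameters where some $t_i$ is
an integer, because the lift of a polygon followed by its reverse is closed.

If $\|v\|\le1$, then $t\mapsto v-e(t)$ maps the cube into itself, and by Brouwer's
theorem it has a fixed point.
So the class of $p$ contains $(x,b+\eps v)$ whenever $\|v\|\le1$.
Every point close enough to $p$ is joined to this set by the lift of two short
segments.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.criterion}]
The set $\pi^{-1}(B\smallsetminus O)$ is compact.
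By (1) and Lemma~\ref{l.open}, for small $\eps$ each of its points is interior to
its own class. The set is also connected, so it lies in a single class.

Let $p_0\in\pi^{-1}(\overline O)$.
By (2), there is a closed polygon $\Gamma$ based at $p_0$ such that
$d\zeta\big(\int_\Gamma\omega_{\pi(p_0)}\big)\ne0$.
Reversing $\Gamma$ if necessary, we make this number positive.
By \eqref{e.lift} and compactness, there is $\delta>0$ such that, for all small
$\eps$, every $p\in\pi^{-1}(\overline O)$ is joined by an $su$-path to a nearby
fiber on which $\zeta\circ\pi$ is at least $\zeta(\pi(p))+\delta\eps$.
Since $\zeta$ is bounded on $\overline O$, finitely many such steps lead out of
$\pi^{-1}(\overline O)$.
So every class meets $\pi^{-1}(B\smallsetminus O)$, and $f_\eps$ is accessible.
\end{proof}

\section{Proof of Theorem~\ref{t.generic}}\label{s.generic}

\subsection{Covectors that Decay in Both Directions}

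If we ask only for some $\theta<1$, then one orbit can take the place of the
invariant hypersurface.

\begin{prop}\label{p.covector}
Let $f$ be a $C^\infty$ diffeomorphism of $M$, and let $p$ be a point outside the
closure of $\{f^j(p): j\ne0\}$.
Suppose that there are a nonzero $\xi\in T^*_pM$ and $c>0$ such that
$$
\|\xi\circ(D_pf^n)^{-1}\|\le Ce^{-c|n|}\qquad\text{for all }n\in\Z .
$$
Then $f$ is $\theta$-irregular for some $\theta<1$.
\end{prop}

\begin{proof}
Fix $L\ge1$ with $\|Df^{\pm1}\|\le e^L$.
By Lemma~\ref{l.chain}, $\|D^if^{\pm n}\|\le Ce^{iLn}$ everywhere.
Take local coordinates $u=(u_1,u_2,\dots)$ centered at $p$, with $du_1(p)=\xi$,
and extend them to smooth functions on $M$. Put
$$
r_n=e^{-(3L+c)n},\qquad \lambda_n=e^{(4L+2c)n},\qquad \mu=e^{4L+c}.
$$
Let $\chi$ be a smooth function with values in $[0,1]$, supported in
$\{\frac12<|u|<1\}$ and equal to $1$ on some ball.
For large $n$ define
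$$
\psi_n=\chi(u/r_n)\cos(\lambda_nu_1)
$$
in the chart, and $\psi_n=0$ elsewhere.

The support of $\psi_n\circ f^{-n}$ lies within distance $Ce^{Ln}r_n$ of $f^n(p)$.
On this support,
$$
\lambda_n\|D(u_1\circ f^{-n})\|\le C\lambda_n\big(e^{-cn}+e^{2Ln}e^{Ln}r_n\big)\le C\mu^n .
$$
We also have
\begin{align*}
\lambda_n\|D^i(u_1\circ f^{-n})\|&\le Ce^{(4L+2c+iL)n}\le C\mu^{in}&&\text{for }i\ge2,\\
r_n^{-1}\|D^i(u\circ f^{-n})\|&\le Ce^{(3L+c+iL)n}\le C\mu^{in}&&\text{for }i\ge1 .
\end{align*}
Hence $\|\psi_n\circ f^{-n}\|_{C^k}\le C\mu^{kn}$ for every $k$.
The same holds for $\psi_n\circ f^n$.
So Lemma~\ref{l.sum} gives a continuous function $\Phi$ whose coboundary is $C^k$.

For $0<|j|\le n$, the support of $\psi_n\circ f^{-j}$ lies within distance
$Ce^{Ln}r_n$ of $f^j(p)$, and this distance tends to zero.
If $n_1$ is large, all these supports miss a fixed neighborhood of $p$.
In that neighborhood $\Phi=\sum_n\kappa_n\psi_n$, and the terms have disjoint
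supports.
So for each large $n$ we have $\Phi=\kappa_n\cos(\lambda_nu_1)$ on a ball of radius
comparable to $r_n$, which is much larger than $\lambda_n^{-1}$.
If $\Phi$ is $C^\beta$, then $\kappa_n\lambda_n^\beta$ must be bounded, and thus
$\beta(4L+2c)\le k(4L+c)$.
Any $\theta$ with $\frac{4L+c}{4L+2c}<\theta<1$ has the required property.
\end{proof}

\subsection{Heterodimensional Cycles}

A diffeomorphism has a \emph{heterodimensional cycle} if it has transitive
hyperbolic sets $\Lambda$ and $\Lambda'$ with different stable dimensions such
that $W^u(\Lambda)\cap W^s(\Lambda')$ and $W^s(\Lambda)\cap W^u(\Lambda')$ are both
nonempty. We need two results from the literature.

\begin{otherthm}[Catalan \cite{Ca}, Theorem E]\label{t.catalan}
If $\dim M\ge3$, there is an open and dense subset $\mathcal A$ of
$\Diff^1_\vol(M)$ in which every non-Anosov map has a (robust) heterodimensional
cycle.
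\end{otherthm}

\begin{otherthm}[Avila \cite{Av}]\label{t.avila}
The set $\Diff^\infty_\vol(M)$ is dense in $\Diff^1_\vol(M)$.
\end{otherthm}

\begin{proof}[Proof of Theorem~\ref{t.generic}]
By these two theorems, $\mathcal A\cap\Diff^\infty_\vol(M)$ is $C^1$ open and dense
in $\Diff^\infty_\vol(M)$. Let $f$ be a non-Anosov map in this set.
Label the two sets of its cycle so that
$$
\dim E^u(\Lambda)+\dim E^s(\Lambda')<\dim M,
$$
and take $p\in W^u(\Lambda)\cap W^s(\Lambda')$.
The sets $\Lambda$ and $\Lambda'$ are disjoint and invariant, so $p$ belongs to
neither. Thus $p$ lies outside the closure of its other iterates.

By the dimension count, some nonzero covector $\xi$ vanishes on both $T_pW^s(p)$
and $T_pW^u(p)$.
Let $F$ be a complement to $T_pW^s(p)$.
Since the forward orbit of $p$ approaches $\Lambda'$, the maps $Df^n$ expand $F$
exponentially, and $Df^n(F)$ keeps a definite angle with the stable space at
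$f^n(p)$.
The covector $\xi\circ(D_pf^n)^{-1}$ vanishes on the stable space and is
exponentially small on $Df^n(F)$.
Hence it decays exponentially as $n\to+\infty$.
The same argument applies as $n\to-\infty$, using $\Lambda$.
Proposition~\ref{p.covector} completes the proof.
\end{proof}

\end{document}
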